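\documentclass[11pt]{article}
\usepackage[a4paper,body={160mm,235mm},centering]{geometry}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\m}{\mathcal}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\def\<{\langle}
\def\>{\rangle}

\title{\bf Strong solvability of stochastic Lagrangian equations for Navier--Stokes flows of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stochastic differential equation whose drift is a Leray solution of the three-dimensional Navier--Stokes system. It has a pathwise unique strong solution from every point outside a set of zero one-dimensional Hausdorff measure, and it may have no strong solution from any point of a set of dimension one. This disproves a conjecture of Galeati. We also show that the expectation in the Constantin--Iyer formula may diverge everywhere.
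\end{abstract}

\section{Introduction}

This paper deals with the stochastic Lagrangian trajectories of a viscous incompressible fluid. These are the solutions of the equation
\begin{equation}\label{sde}
\left\{\begin{array}{l}
dX_t=u(t,X_t)\,dt+\sigma\,dW_t,\quad t\geq0,\\
X_0=x\in\R^3,
\end{array}\right.
\end{equation}
where $\sigma>0$ and $W$ is a Brownian motion in $\R^3$. The velocity $u$ is a Leray solution of the Navier--Stokes system
\begin{equation}\label{ns}
\left\{\begin{array}{l}
\partial_tu+u\cdot\nabla u+\nabla p=\Delta u,\quad \dv u=0,\\
u(0,\cdot)=u_0\in L^2(\R^3).
\end{array}\right.
\end{equation}
Equation \eqref{sde} has a weak solution for every $x$. We call $x$ \emph{exceptional} if pathwise uniqueness fails. From any other point there is a unique strong solution.

Our purpose is to find how large the exceptional set can be. Galeati \cite{Ga} proved that it is Lebesgue negligible, and that it is empty when $u_0\in H^{1/2}$. He conjectured that the assumption $u_0\in H^{1/2}$ can be dropped. We show that the conjecture is false and we give a sharp substitute. The exceptional set always has zero one-dimensional Hausdorff measure (Theorem~\ref{upper}). For each $\sigma>0$ it may have Hausdorff dimension one, even if $u$ is smooth for all $t>0$ and satisfies the energy equality (Theorem~\ref{lower}). From the points that we construct, the solution of \eqref{sde} is unique in law but is not a function of the noise.

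Equations with singular drift have a large literature. Strong solutions exist under the Ladyzhenskaya--Prodi--Serrin condition, see Krylov and R\"ockner \cite{KR} and, for the critical case, R\"ockner and Zhao \cite{RZ}. The energy inequality is far from implying this condition. For Leray solutions, Zhang and Zhao \cite{ZZ} constructed weak solutions of \eqref{sde}, and Robinson and Sadowski \cite{RS} proved almost everywhere uniqueness for $\sigma=0$ and $u_0\in H^{1/2}$. As far as we know, the two results of \cite{Ga} quoted above were the best available.

In the negative direction, uniqueness in law can fail for supercritical divergence-free drifts \cite{LR}, \cite{RZZ}, including very weak solutions of \eqref{ns} obtained by convex integration \cite{LRZ}. Equations with additive noise and no strong solution were constructed by Hess-Childs and Rowan \cite{HR}, and by Luo and Zhao \cite{LZ}. The example of \cite{LZ} is the closest to ours: it is a critical divergence-free drift built at the parabolic scale $\sqrt t$. In our problem the drift cannot be designed freely. Only $u_0$ can be chosen, it must have finite energy, and there is no external force.

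\smallskip

The same construction bears on the probabilistic representation of \eqref{ns}. Let $\sigma=\sqrt2$, let $A_t$ be the inverse of the flow $x\mapsto X_t(x)$, and let $\Pi$ be the Leray projector. Constantin and Iyer \cite{CI} proved that regular solutions satisfy
\begin{equation}\label{ci}
u(t,\cdot)=\Pi\,\E\big[(\nabla A_t)^{T}\,u_0(A_t)\big].
\end{equation}
Whether this formula makes sense for Leray solutions is left open in \cite{Zh} and \cite{Ga}. In \cite{Ga} the H\"older continuity of the flow and moment bounds for its derivative are left open too. We show that the random vector in \eqref{ci} can fail to be integrable at every point and at every positive time, and that the flow may have no continuous version (Theorem~\ref{divergence} and Remark~\ref{last}).

\smallskip

Some of our estimates resemble an idea used by Briand and Confortola \cite{BC} to differentiate backward stochastic equations with monotone generators. The difference of two solutions and the derivative with respect to the data solve linear equations, and these should be estimated through a one-sided bound on the coefficient, whatever its size. One-sided bounds appear here three times. For \eqref{sde}, a one-sided upper bound of mean size $o(1/t)$ gives uniqueness. For \eqref{ns} linearized around a strong vortex, the coefficient has size $C/t$ with $C$ large, but in a suitable norm its monotonicity constant is $1/(8t)$ plus an integrable term. Finally, for \eqref{sde} linearized around the same vortex, another change of norm gives a one-sided \emph{lower} bound $K/t$ with $K$ large. This bound applies both to differences and to derivatives.

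Several ideas are borrowed. Shear and noise are known to produce a positive Lyapunov exponent, with a $2/3$ power law \cite{BG}, \cite{CE}, and such an exponent is known to repel the two-point motion from the diagonal \cite{BS}. We give an explicit version which survives perturbations. The stability of a straight vortex of any circulation is due to Bedrossian, Germain and Harrop-Griffiths \cite{BGH}, and large data varying slowly in one direction were treated by Chemin and Gallagher \cite{CG}. Our time-dependent norm is a ghost weight in the spirit of Alinhac \cite{Al}. The upper bound on the exceptional set uses the scaled energies of Caffarelli, Kohn and Nirenberg \cite{CKN} (see \cite{KMT} for their use at the initial time), a local form of the bound on the total speed \cite{FGT}, \cite{Ta}, and the maximal function estimate of Crippa and De Lellis \cite{CD}.

The paper is arranged in five sections. Section~\ref{sec-not} collects notations and known facts. Section~\ref{sec-lin} treats the linearized equation near a vortex and gives a criterion for the absence of strong solutions. Section~\ref{sec-ns} contains the results on \eqref{ns}. In Section~\ref{sec-app} we apply them to the exceptional set and to formula \eqref{ci}.

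\section{Notations}\label{sec-not}

\subsection{Vector fields and stochastic equations}

The norm of $L^q(\R^3)$ is written $\|\cdot\|_q$, and $\nabla b$ is the Jacobian matrix of a vector field $b$. For $x\in\R^3$ we set $x_h=(x_1,x_2)$, $r=|x_h|$, $z=x_3$ and $x^\perp=(-x_2,x_1,0)$. For $y\in\R^2$, $y^\perp=(-y_2,y_1)$. A vector field $w$ is axisymmetric if its cylindrical components $w_r,w_\theta,w_z$ depend only on $(r,z)$. We write $\hat t=\min(t,1)$, and $\m H^1$ is the one-dimensional Hausdorff measure. The constants $c,C>0$ may change from line to line.

A solution of
\begin{equation}\label{sdeb}
X_t=x+\int_0^tb(s,X_s)\,ds+\sigma W_t,\qquad t\geq0,
\end{equation}
is a continuous process satisfying \eqref{sdeb} and adapted to a filtration in which $W$ is a Brownian motion. It is strong if it is adapted to the augmented filtration of $W$. Pathwise uniqueness means that two solutions with the same $x$, the same filtration and the same $W$ coincide. No further condition is imposed on the solutions.

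\begin{lemma}\label{compact}
Suppose that $b(t,\cdot)$ is continuous for a.e.\ $t$ and that $\|b(t)\|_\infty$ is locally integrable on $[0,\infty)$. Let $\|b_n(t)\|_\infty\leq\|b(t)\|_\infty$ and $b_n(t,\cdot)\to b(t,\cdot)$ locally uniformly, for a.e.\ $t$. Let $X^n,\bar X^n$ solve \eqref{sdeb} with drift $b_n$, the same noise, and starting points tending to $x$. Then the laws of $(X^n,\bar X^n,W)$ are tight, and every limit point is the law of two solutions of \eqref{sdeb} and their common noise.
\end{lemma}

\begin{proof}
The paths of $X^n-\sigma W$ and $\bar X^n-\sigma W$ have a common deterministic modulus of continuity on bounded intervals. This gives tightness. The equations pass to the limit by Skorokhod's representation and dominated convergence. Independence of the future increments of $W$ from the past of the triple is preserved by weak convergence.
\end{proof}

We use two classical bounds on the transition density $p(s,x;t,y)$ of \eqref{sdeb} in $\R^d$, for a drift which is Lipschitz in space and bounded by $M$ on $[s,t]$. By Aronson \cite{Ar},
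\begin{equation}\label{aronson}
p(s,x;t,y)\geq c(M,R,\sigma,t-s)>0\qquad\text{for }|x-y|\leq R.
\end{equation}
If $\dv b=0$, then Nash's argument \cite{Na} (see also \cite{CL}) gives, whatever $M$,
\begin{equation}\label{nash}
p(s,x;t,y)\leq C_d\,\big(\sigma^2(t-s)\big)^{-d/2}.
\end{equation}

\subsection{The class of Leray solutions}

We adopt the definition of \cite{Ga}.

\begin{definition}
Let $u_0\in L^2$ be divergence-free. A Leray solution is a limit in $L^2_{\rm loc}([0,\infty);L^2)$ of solutions $u^n$ of \eqref{ns} with the nonlinear term replaced by $(\varrho_n*u^n)\cdot\nabla u^n$. Here $(\varrho_n)$ is a sequence of standard mollifiers, and the data $u^n_0$ are smooth, divergence-free and tend to $u_0$ in $L^2$.
\end{definition}

We call a solution \emph{classical} on a time interval if it is continuous there with values in every $H^k$. The following properties of a Leray solution can be found in \cite{RRS} and \cite{FGT}. It satisfies the energy inequality, it is classical on an open set of times of full measure, and $\|u(t)\|_\infty$ is locally integrable on $[0,\infty)$. Moreover
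\begin{equation}\label{duhamel}
u(t)=e^{t\Delta}u_0-\int_0^te^{(t-s)\Delta}\Pi\dv(u\otimes u)(s)\,ds,
\end{equation}
and the kernel of $e^{t\Delta}\Pi\dv$ is bounded by $C(|y|+\sqrt t)^{-4}$. Lemma~\ref{compact}, with $b_n=\varrho_n*u$, shows that \eqref{sde} has a solution for every $x$.

The next statement is taken from \cite[Section 1.1 and Theorem 1.3]{Ga}.

\begin{proposition}\label{galeati}
Let $u$ be a Leray solution and $\sigma>0$. For Lebesgue a.e.\ $x$, strong existence and pathwise uniqueness hold for \eqref{sde}. For a.e.\ $s>0$, $u(s+\cdot)$ is again a Leray solution.
\end{proposition}

We also need the standard theory of classical solutions, see \cite{RRS} and \cite[Section 4]{KNSS}. A divergence-free datum in $\bigcap_kH^k$ generates a unique classical solution, which is axisymmetric if the datum is. It can be continued as long as it is bounded, and after the initial time its $H^k$ norms are controlled by its energy and its supremum. If $|u|\leq Mh^{-1/2}$ on $[s,t]$ and $t-s\leq h$, then
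\begin{equation}\label{reg}
\|\nabla^2u(t)\|_\infty\leq C(M)\,h^{-3/2},
\end{equation}
provided that either $t-s\geq h/2$ or $h\|\nabla u(s)\|_\infty+h^{3/2}\|\nabla^2u(s)\|_\infty\leq M$.

\section{The linearized equation near a vortex}\label{sec-lin}

Fix $\sigma>0$. For $\Gamma>0$, the Lamb--Oseen vortex of circulation $8\pi\Gamma$ is the planar field
\begin{equation}\label{oseen}
V(t,y)=\Gamma y^\perp\int_0^\infty\frac{e^{-|y|^2/4(s+t)}}{(s+t)^2}\,ds
=\frac1{\sqrt t}\,V_1\Big(\frac y{\sqrt t}\Big),
\end{equation}
where $V_1(\xi)=\Gamma\,\Omega(|\xi|)\,\xi^\perp$ and $\Omega(r)=4r^{-2}(1-e^{-r^2/4})$. The field $V_1$ is smooth and bounded, with bounded derivatives. If $dY=V(t,Y)\,dt+\sigma\,dW$ and $dv=\nabla V(t,Y)v\,dt$, then in the time scale $\log t$ the pair $(Y_t/\sqrt t,v_t)$ has the generator
$$
\m G=\frac{\sigma^2}2\Delta_\xi+\Big(V_1(\xi)-\frac\xi2\Big)\cdot\nabla_\xi+\big(\nabla V_1(\xi)v\big)\cdot\nabla_v .
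$$
The function $\m G\log|v|$ is of order $\Gamma$ and has no sign. We are going to correct $\log|v|$ so as to obtain a lower bound. We begin with a constant shear $\kappa\in\R$, that is, with the operator
$$
\m L_\kappa=\tfrac12\partial_\varphi^2+\kappa\,a\,\partial_b,\qquad (a,b)=\rho(\cos\varphi,\sin\varphi)\in\R^2\setminus\{0\}.
$$

\begin{lemma}\label{angle}
Let $m\in(0,1]$ be the root of $\kappa^2m^3=4(1-m)$, and set $k=\sqrt{1-m}$, $\beta=\kappa m^2/2$,
$$
q=1+k^2\cos2\varphi+\beta\sin2\varphi,\qquad y=1-\frac mq,\qquad g=\frac12\log q+\frac{k^2y^2}{128}.
$$
Then $q\geq m/2$, $g$ is smooth in $(\kappa,\varphi)$, and
$$
{\bf(a)}\quad\m L_\kappa(\log\rho+g)\geq\frac{k^4}{64\,m};\qquad\quad
{\bf(b)}\quad|(\kappa\partial_\kappa)^jg|\leq C\min(1,|\kappa|),\quad j=1,2.
$$
\end{lemma}

\begin{proof}
The root $m$ is smooth in $\kappa$ by the implicit function theorem. Since $\beta^2=mk^2$, we have $k^4+\beta^2=k^2$, so that $q=1+k\cos(2\varphi-\varphi_0)$ for some $\varphi_0$. Writing a prime for $\partial_\varphi$, we deduce
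\begin{equation}\label{q1}
q\geq1-k\geq m/2,\qquad |y|\leq k,\qquad (q'/q)^2=4(k^2-y^2)/m.
\end{equation}
Let $Q=\rho^2q=(2-m)a^2+2\beta ab+mb^2$. Then $Q\geq2|ab|\sqrt m\,(\sqrt{2-m}-\sqrt{1-m})$, whence
\begin{equation}\label{q2}
|\sin2\varphi|\leq3q/\sqrt m.
\end{equation}

\textbf{(a)} The operator $\m L_\kappa$ maps $a^2+b^2$ to $2\kappa ab$, $a^2-b^2$ to $-2\kappa ab-2(a^2-b^2)$, and $2ab$ to $2\kappa a^2-4ab$. Set $\lambda=2k^2/m$. Since $\kappa\beta=\lambda$ and $\kappa m=2\beta/m$, we find $\m L_\kappa Q=\lambda Q$. By \eqref{q1},
$$
\m L_\kappa\big(\tfrac12\log Q\big)=\frac\lambda2-\frac14\Big(\frac{q'}q\Big)^2=\frac{y^2}m .
$$
From $y=1-m\rho^2/Q$ we obtain
$$
\m L_\kappa y=-\frac mq\Big(\kappa\sin2\varphi-\lambda+\Big(\frac{q'}q\Big)^2\Big),\qquad y'=(1-y)\frac{q'}q .
$$
Now $|\kappa|\leq2m^{-3/2}$, $m/q\leq2$ and $|(q'/q)^2-\lambda|\leq2/m$. With \eqref{q2} this gives $|\m L_\kappa y|\leq10/m$. Also $(1-y)^2(k^2-y^2)\geq k^2-3|y|$. Hence
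$$
\m L_\kappa(y^2)=2y\,\m L_\kappa y+(y')^2\geq(4k^2-32|y|)/m,
$$
and therefore $m\,\m L_\kappa(\log\rho+g)\geq y^2-k^2|y|/4+k^4/32\geq k^4/64$.

\textbf{(b)} Let $D=\kappa\partial_\kappa$. Differentiating the equation of $m$ gives $Dm=-2m(1-m)/(3-2m)$. Thus $|D^jm|\leq Ck^2m$ and $|D^j\beta|\leq Ck\sqrt m$ for $j=1,2$. By \eqref{q1} and \eqref{q2}, $|D^jq|\leq Ckq$. It follows that $|D^j\log q|\leq Ck$, $|D^jy|\leq C$ and $|D^j(k^2y^2)|\leq Ck^2$. Finally $k\leq\min(1,|\kappa|/2)$.
\end{proof}

\begin{proposition}\label{lyap}
For every $K\geq1$ there is $\Gamma_0=\Gamma_0(\sigma,K)$ with the following property. If $\Gamma\geq\Gamma_0$, there are a smooth function $F$ on $\R^2\times(\R^2\setminus\{0\})$ and a constant $C_F$ such that
$$
\m GF\geq K+2,\qquad \big|F(\xi,v)-\log|v|\big|\leq C_F\log(2+|\xi|),\qquad |\nabla_\xi F|+|v|\,|\nabla_vF|\leq C_F .
$$
\end{proposition}

\begin{proof}
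Let $\Gamma\geq1$. The constants $c,C$ depend only on $\sigma$. For $\xi\neq0$ put $r=|\xi|$, $a=v\cdot\xi/r$ and $b=v\cdot\xi^\perp/r$. We have $\nabla V_1(\xi)v=\Gamma\Omega(r)v^\perp+\Gamma\Omega'(r)\,a\,\xi^\perp$. A simultaneous rotation of $\xi$ and $v$ does not change $(r,a,b)$, and a rotation of $\xi$ alone only shifts $\varphi$. So, on functions of $(r,a,b)$,
$$
\m G=\m R+\frac{\sigma^2}{r^2}\,\m L_{\kappa(r)},\qquad
\m R=\frac{\sigma^2}{2r^2}(r\partial_r)^2-\frac12\,r\partial_r,
$$
where
$$
\kappa(r)=\frac{\Gamma r^3\Omega'(r)}{\sigma^2}=-\frac{8\Gamma}{\sigma^2}\int_0^{r^2/4}se^{-s}\,ds .
$$
Choose a smooth function $\psi(r)$, independent of $\Gamma$, equal to $r^2/\sigma^2$ for $r\leq\sigma$ and to $-2\log r$ for $r\geq2\sigma$. Then $\m R\psi$ is bounded, and $\m R\psi\geq1$ outside $[\sigma,2\sigma]$. We set
$$
F=\log|v|+g(\kappa(r),\varphi)+\Gamma^{3/5}\psi(r).
$$
The functions $k^2/r^2$ and $\beta/r^2$ are smooth in $r^2$, while $r^2\cos2\varphi$ and $r^2\sin2\varphi$ are polynomials in $\xi$ and $v/|v|$. Hence $F$ extends smoothly to $\xi=0$. Since $\kappa(r)$ and $\kappa'(r)$ are bounded for fixed $\Gamma$, the last two inequalities of the statement hold.

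The function $\vartheta=r\kappa'/\kappa$ does not depend on $\Gamma$, and both $\vartheta$ and $r\vartheta'$ are bounded. As $|\kappa|\leq C\Gamma r^4$, Lemma~\ref{angle}(b) gives
$$
|\m Rg|\leq C(1+r^{-2})\min(1,|\kappa|)\leq C\big(1+r^{-2}|\kappa|^{1/2}\big)\leq C\Gamma^{1/2}.
$$
By Lemma~\ref{angle}(a), the term $\sigma^2r^{-2}\m L_\kappa F$ is nonnegative. On $[\sigma,2\sigma]$ it exceeds $c\Gamma^{2/3}$, because $|\kappa|\geq c\Gamma$ there and $1/m\geq(|\kappa|/2)^{2/3}$. Consequently
$$
\m GF\geq\min\big(\Gamma^{3/5},\,c\Gamma^{2/3}-C\Gamma^{3/5}\big)-C\Gamma^{1/2},
$$
which tends to infinity with $\Gamma$.
\end{proof}

We turn this into a pathwise lower bound which tolerates adapted errors.

\begin{proposition}\label{growth}
Let $K\geq1$ and $\Gamma\geq\Gamma_0(\sigma,K)$. There is $\eta>0$, and for each $\ep\in(0,1)$ there is $t_\ep\in(0,1)$, such that the following holds. Let $0<t_0<t_\ep$ and let $\tau$ be a stopping time with values in $[t_0,t_\ep]$. Let $Y,v$ be continuous adapted processes in $\R^2$ such that, on $[t_0,\tau)$,
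\begin{gather*}
dY_t=\big(V(t,Y_t)+e_t\big)dt+\sigma\,dW_t,\qquad dv_t=\big(\nabla V(t,Y_t)v_t+f_t\big)dt,\\
v_t\neq0,\qquad |Y_t|\leq\sqrt t\,\log(1/t),\qquad \sqrt t\,|e_t|\leq\eta .
\end{gather*}
Then, with probability at least $3/4$, the inequality
\begin{equation}\label{grow}
|v_t|\geq s^\ep\,(t/s)^K\,|v_s|
\end{equation}
holds for all $t_0\leq s\leq t\leq\tau$ such that $\theta|f_\theta|\leq\eta|v_\theta|$ for a.e.\ $\theta\in(s,t)$.
\end{proposition}

\begin{proof}
Take $\eta=1/C_F$ and put $F_t=F(Y_t/\sqrt t,v_t)$. For $s,t$ as in the statement, with $t<\tau$, It\^o's formula gives
$$
F_t-F_s\geq(K+1)\log(t/s)+N_t-N_s,\qquad
N_t=\sigma\int_0^t\mathbf 1_{[t_0,\tau)}(\theta)\,\theta^{-1/2}\,\nabla_\xi F\cdot dW_\theta .
$$
We have $d\<N\>_t\leq\sigma^2C_F^2\,dt/t$. With $s_n=e^{-n}$, the exponential martingale inequality yields
$$
\P\Big(\exists\,t\geq s_n:\ |N_t-N_{s_n}|>\log(t/s_n)+\ep n/8\Big)\leq2e^{-c\ep n}.
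$$
For small $t_\ep$, the sum of these bounds over $n\geq\log(1/t_\ep)$ is at most $1/4$. Suppose that none of these events occurs, and take $n$ such that $s_n\leq s<s_{n-1}$. Then $N_t-N_s\geq-\log(t/s)-2-\ep n/4$, so that
$$
\log\frac{|v_t|}{|v_s|}\geq K\log\frac ts-3-\frac\ep4\log\frac1s-2C_F\log\Big(2+\log\frac1s\Big).
$$
This implies \eqref{grow} if $t_\ep$ is small. The case $t=\tau$ follows by continuity.
\end{proof}

We now consider \eqref{sdeb} in $\R^d$, $d\in\{2,3\}$, with $x=0$. When $d=3$ we identify $V$ with the field $(V(t,x_h),0)$.

\begin{hypothesis}\label{hyp}
The drift $b$ is of class $C^1$ on $(0,\infty)\times\R^d$, and there are $M>0$ and $\delta\in(0,1)$ such that
\begin{description}
\item[(i)] $\hat t^{\,1/2}|b(t,x)|+\hat t\,|\nabla b(t,x)|\leq M$ for all $t>0$ and $x\in\R^d$;
\item[(ii)] $\sqrt t\,|(b-V)(t,x)|+t\,|\nabla(b-V)(t,x)|\leq t^\delta$ for all small $t$ and $|x|\leq\sqrt t\,\log(1/t)$.
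\end{description}
\end{hypothesis}

For $t_0>0$ we set $\tau_W=\inf\{t\geq t_0:\ 2\sigma|W_t|\geq\sqrt t\,\log(1/t)\}$. By the law of the iterated logarithm, for all small $t_*$,
\begin{equation}\label{lil}
\P(\tau_W\leq t_*)\leq1/8\qquad\text{for every }t_0\in(0,t_*).
\end{equation}

\begin{proposition}\label{nostrong}
Assume Hypothesis~\ref{hyp} with $\Gamma\geq\Gamma_0(\sigma,1)$, and let $x=0$.
\begin{description}
\item[(a)] Equation \eqref{sdeb} has two distinct solutions driven by the same Brownian motion.
\item[(b)] All its solutions have the same law, and none of them is strong.
\end{description}
\end{proposition}

\begin{proof}
\textbf{(a)} We fix a small $t_*$, independently of $t_0\in(0,t_*)$. Let $X,\bar X$ solve the equation with drift $b\mathbf 1_{t\geq t_0}$, starting from $0$ and from $\sqrt{t_0}\,\mathbf e_1$. Put $Y=X_h$, $v=\bar X_h-X_h$ and $D_t=|v_t|/\sqrt t$, so that $D_{t_0}=1$. Let
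$$
\tau=t_*\wedge\tau_W\wedge\inf\{t\geq t_0:\ D_t=t^{\delta/2}\}.
$$
On $[t_0,\tau)$, both $|X_t|$ and $|\bar X_t|$ are at most $(1+2M)\sqrt t+\sigma|W_t|\leq\sqrt t\,\log(1/t)$. By (ii) and Taylor's formula for $V$, the pair $(Y,v)$ solves the equations of Proposition~\ref{growth}, with noise $W_h$ and
$$
\sqrt t\,|e_t|\leq t^\delta,\qquad t|f_t|/|v_t|\leq2t^\delta/D_t+CD_t\leq2t^{\delta/2}+CD_t .
$$
Choose $d_0\in(0,1)$ with $Cd_0\leq\eta/2$. We require that $t_*\leq t_{\delta/4}$, $2t_*^{\delta/2}\leq\eta/2$ and $t_*^{\delta/4}<d_0$.

With probability at least $1/2$, we have $\tau_W>t_*$ and the conclusion of Proposition~\ref{growth} holds with $K=1$, $\ep=\delta/4$. On this event suppose that $D_\tau=\tau^{\delta/2}$, and let $s$ be the last time before $\tau$ at which $D=d_0$. Then \eqref{grow} applies on $[s,\tau]$ and gives
$$
D_\tau\geq s^{\delta/4}(\tau/s)^{1/2}d_0\geq\tau^{\delta/4}d_0>\tau^{\delta/2},
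$$
a contradiction. Therefore $\P\big(|X_{t_*}-\bar X_{t_*}|\geq t_*^{(1+\delta)/2}\big)\geq1/2$. We let $t_0\to0$ and apply Lemma~\ref{compact}. The event is closed in path space, so the inequality holds in the limit.

\textbf{(b)} For positive times the drift is Lipschitz, so all solutions are Markov with the same transition kernels. For $s\leq1/4$, let $P_s$ be the kernel which takes $X_s/\sqrt s$ to $X_{4s}/\sqrt{4s}$. By (i),
$$
\int|\xi'|\,P_s(\xi,d\xi')\leq|\xi|/2+C_1,
$$
with $C_1$ independent of $s$. By scaling and \eqref{aronson}, for $|\xi|\leq5C_1$ the measure $P_s(\xi,\cdot)$ dominates a fixed positive multiple of the Lebesgue measure on the unit ball. Under these two conditions, \cite[Theorem 1.3]{HM} provides $\gamma>0$ and $\gamma'<1$, depending only on the constants involved, such that $P_s$ contracts the distance $\int(1+\gamma|\xi|)\,|\nu-\nu'|(d\xi)$ between probability measures by the factor $\gamma'$. Every solution satisfies $\E|X_s|\leq C\sqrt s$ for $s\leq1$. Iterating from time $4^{-n}t$ and letting $n\to\infty$, we see that the law of $X_t$ is determined for each $t\leq1$. So is the law of $X$.

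We conclude by the usual argument \cite{Ch}. Since $W$ is a function of $X$, the law of $(X,W)$ is unique. If one solution were of the form $X=\Psi(W)$, every solution would satisfy $X=\Psi(W)$, which contradicts (a).
\end{proof}

\begin{remark}
The proposition applies to the planar vortex $b=V$ itself. Some condition on $\Gamma$ is needed. Indeed $r|\Omega'(r)|\leq2/e$, so $\<\nabla V(t,y)v,v\>\leq\Gamma|v|^2/(et)$. Two solutions then satisfy $|X_t-\bar X_t|\leq C(t/s)^{\Gamma/e}\sqrt s$ for all $s<t$, and pathwise uniqueness holds for $\Gamma<e/2$.
\end{remark}

\section{The Navier--Stokes system}\label{sec-ns}

We first construct a Leray solution which satisfies Hypothesis~\ref{hyp} around many points. Then we estimate an arbitrary Leray solution near the initial time.

\subsection{A pinched vortex}\label{ssec-pinch}

A straight vortex line has infinite energy per unit length. We replace it by a tube whose thickness vanishes only on a Cantor set. In this subsection the constants may depend on $\Gamma$, but not on the parameter $L\geq1$ introduced below.

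Let $\m C\subset[0,1]$ be the symmetric Cantor set whose $n$-th generation consists of $2^n$ intervals of length $l_n=2^{-n}(n+1)^{-2}$. An interval of length less than $l_n$ meets at most two of them. By the mass distribution principle, $\m C$ has Hausdorff dimension one. The $l_n$-neighbourhood of $\m C$ has measure at most $3(n+1)^{-2}$, so $\log{\rm dist}(\cdot,\m C)$ is locally integrable.

For $s\in(0,1)$, let $\chi_s$ be the indicator of the $2s^{1/8}$-neighbourhood of $\m C$, mollified at scale $s^{1/8}$. Then $0\leq\chi_s\leq1$, $\chi_s=1$ on $\m C$, $\chi_s=0$ at distance greater than $3s^{1/8}$ from $\m C$, and $|\chi_s^{(j)}|\leq C_js^{-j/8}$. We define
\begin{equation}\label{datum}
u_0(x)=\Gamma x^\perp\int_0^1\frac{e^{-r^2/4s}}{s^2}\,\chi_s(z/L)\,ds,\qquad \Sigma=\{(0,0,Lz):\ z\in\m C\}.
\end{equation}
Only the values $s\geq s(z):=({\rm dist}(z/L,\m C)/3)^8$ contribute. So $u_0=0$ where $s(z)\geq1$, and elsewhere
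$$
|u_0|\leq\frac{4\Gamma}r\big(e^{-r^2/4}-e^{-r^2/4s(z)}\big),\qquad \int_{\R^2}|u_0|^2\,dx_h\leq C\Big(1+\log\frac1{s(z)}\Big).
$$
Hence $u_0\in L^2$. It is axisymmetric and divergence-free. Since $s^{-2}e^{-r^2/4s}x^\perp$ is a multiple of the rotated gradient of the planar heat kernel at time $s$, the field $U(t)=e^{t\Delta}u_0$ is
$$
U=\omega\,x^\perp,\qquad \omega(t,r,z)=\Gamma\int_0^1\frac{e^{-r^2/4(s+t)}}{(s+t)^2}\,\chi_{s,t}(z)\,ds,\qquad \chi_{s,t}=e^{t\partial_z^2}\big[\chi_s(\cdot/L)\big].
$$

We look for $u=U+w$ with $w$ axisymmetric. Then $U\cdot\nabla w=\omega w^\perp$, and $U\cdot\nabla U$ is the radial field $-r\omega^2$. After a change of pressure, \eqref{ns} becomes
\begin{equation}\label{eqw}
\partial_tw-\Delta w+\m Aw+\dv(w\otimes w)+\nabla\tilde p=f,\qquad \dv w=0,
\end{equation}
where the matrix field $\m A(t,x)$ and the force $f$ are given by
$$
\m Aw=2\omega\,w^\perp+(\nabla\omega\cdot w)\,x^\perp,\qquad f=\mathbf e_3\,\partial_z\int_r^\infty\omega(t,\rho,z)^2\rho\,d\rho .
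$$
For $n\leq1$ and $j\leq2$ we have
$$
|(r\partial_r)^n\partial_z^j\omega|\leq C\int_0^1(s+t)^{-2}e^{-r^2/8(s+t)}s^{-j/8}\,ds .
$$
It follows that
\begin{gather}
|\omega|+|r\partial_r\omega|\leq C(t+r^2)^{-1}\qquad(t>0),\label{om1}\\
|r\partial_z\omega|+\sqrt t\,|\partial_z\m A|\leq Ct^{-5/8}\quad(t\leq1),\qquad |\m A|\leq Ct^{-3/2}\quad(t\geq1).\label{om2}
\end{gather}
By \eqref{om1} and the smoothing of the heat flow, $\|\nabla^jU(t)\|_\infty\leq C_jt^{-(j+1)/2}$.

To estimate $f$, note that the $L^2(\R^2)$ norm of $\int_r^\infty e^{-\rho^2/4S}e^{-\rho^2/4S'}\rho\,d\rho$ is a multiple of $(SS'/(S+S'))^{3/2}\leq(SS')^{3/4}$. Moreover $\|\partial_z\chi_{s,t}\|_{L^2(\R)}\leq CL^{-1/2}s^{-1/8}$. Minkowski's inequality gives
\begin{equation}\label{force}
\|f(t)\|_2\leq\frac C{\sqrt L}\int_0^1\frac{ds}{(s+t)^{5/4}}\int_0^1\frac{s^{-1/8}\,ds}{(s+t)^{5/4}}\leq\frac C{\sqrt L}\min\big(t^{-5/8},t^{-5/2}\big).
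\end{equation}

The size of $\m A$ is of order $\Gamma/t$, too large for a direct use of Gronwall's lemma. The next lemma gives a one-sided bound whose singular part does not depend on $\Gamma$. We denote by $\hat w$ the unitary Fourier transform in $z$, with dual variable $\zeta$.

\begin{lemma}\label{monotone}
There is a smooth nondecreasing function $\Lambda\geq0$ on $[0,\infty)$, constant near infinity and depending only on $\Gamma$, such that
$$
-\<\m Aw,w\>_{L^2}-\frac12\|\nabla w\|_2^2-\int\zeta^2\Lambda'(t\zeta^2)\,|\hat w|^2\,dx_h\,d\zeta\leq\Big(\frac1{8t}+Ct^{-5/8}\Big)\|w\|_2^2
$$
for all $t\leq1$ and all axisymmetric divergence-free $w\in\bigcap_kH^k$.
\end{lemma}

\begin{proof}
We have $\m Aw\cdot w=w_\theta(w_r\,r\partial_r\omega+w_z\,r\partial_z\omega)$. The second term is handled by \eqref{om2}. For the first one, $\dv w=0$ gives $r\hat w_r(r,\zeta)=-i\zeta\int_0^r\hat w_z(\rho,\zeta)\rho\,d\rho$. Hence $|\hat w_r(r,\zeta)|\leq|\zeta|\,\|\hat w(\cdot,\zeta)\|_{L^2(\rho\,d\rho)}$. As $\int_0^\infty(t+r^2)^{-2}r\,dr=1/(2t)$ and $(t+r^2)^{-1}\leq1/t$, we obtain
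$$
\Big\|\frac{w_r}{t+r^2}\Big\|_2^2\leq\frac1{t^2}\int\min(1,t\zeta^2)\,|\hat w|^2\,dx_h\,d\zeta .
$$
By \eqref{om1} and Young's inequality, there is $C_2=C_2(\Gamma)$ such that
$$
\int|w_\theta w_r\,r\partial_r\omega|\,dx\leq\frac1{8t}\|w\|_2^2+\frac{C_2}t\int\min(1,t\zeta^2)\,|\hat w|^2\,dx_h\,d\zeta .
$$
Choose $\Lambda$ with $\Lambda'=C_2$ on $[0,2C_2]$. Then $C_2\min(1,y)\leq y/2+y\Lambda'(y)$ for every $y\geq0$, and the result follows.
\end{proof}

\begin{proposition}\label{pinched}
Let $\Gamma>0$. If $L$ is large enough, there is a Leray solution $u$ with datum \eqref{datum} which is classical on $(0,\infty)$, satisfies the energy equality, and is such that $w=u-U$ obeys
\begin{equation}\label{wsmall}
\hat t^{\,1/2}\|w(t)\|_\infty+\hat t\,\|\nabla w(t)\|_\infty\leq\hat t^{\,1/28},\qquad t>0.
\end{equation}
\end{proposition}

\begin{proof}
Let $t_0\in(0,1/2)$ and let $u$ be the classical solution with $u(t_0)=U(t_0)$. Let $[t_0,T)$ be the maximal interval on which it exists and satisfies \eqref{wsmall}. The constants below do not depend on $t_0$.

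For $t\leq1$, let $\m T_t$ be the Fourier multiplier with symbol $e^{-\Lambda(t\zeta^2)}$. This operator and its inverse are bounded on $L^2$, uniformly in $t$. It commutes with derivatives and preserves axisymmetry. It is the sum of a multiple of the identity and of the convolution in $z$ with $t^{-1/2}\phi(z/\sqrt t)$, for a Schwartz function $\phi$. So, by \eqref{om2},
$$
\big\|[\m T_t,\m A]\big\|_{L^2\to L^2}\leq C\sqrt t\,\|\partial_z\m A\|_\infty\leq Ct^{-5/8}.
$$
For $\tilde w=\m T_tw$, equation \eqref{eqw} gives
\begin{multline*}
\frac12\frac d{dt}\|\tilde w\|_2^2+\|\nabla\tilde w\|_2^2+\int\zeta^2\Lambda'(t\zeta^2)\,|\hat{\tilde w}|^2\,dx_h\,d\zeta\\
=-\<\m A\tilde w,\tilde w\>-\<[\m T_t,\m A]w,\tilde w\>+\<\m T_t(w\otimes w),\nabla\tilde w\>+\<\m T_tf,\tilde w\>.
\end{multline*}
The third term on the right is at most $\frac12\|\nabla\tilde w\|_2^2+C\|w\|_\infty^2\|\tilde w\|_2^2$. Lemma~\ref{monotone} and \eqref{wsmall} now yield
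$$
\frac12\frac d{dt}\|\tilde w\|_2^2\leq\Big(\frac1{8t}+Ct^{-13/14}\Big)\|\tilde w\|_2^2+\|f\|_2\|\tilde w\|_2 .
$$
Since $w(t_0)=0$, Gronwall's lemma gives $\|w(t)\|_2\leq C\int_{t_0}^t(t/s)^{1/8}\|f(s)\|_2\,ds$ for $t\leq1$. For $t\geq1$ we use the ordinary energy identity, in which the nonlinear term vanishes and $\|\m A\|_\infty$ is integrable. In view of \eqref{force},
\begin{equation}\label{wl2}
\|w(t)\|_2\leq CL^{-1/2}\,\hat t^{\,3/8},\qquad t\in[t_0,T).
\end{equation}

On $[t_0,T)$ we have $|u|\leq C\hat t^{\,-1/2}$. We apply \eqref{reg} with $h=\hat t$ and $s=\max(t_0,t-h/2)$, and find $\|\nabla^2w(t)\|_\infty\leq Ch^{-3/2}$. The rescaled field $\bar w(y)=\sqrt h\,w(t,\sqrt h\,y)$ thus satisfies $\|\nabla^2\bar w\|_\infty\leq C$ and $\|\bar w\|_2\leq CL^{-1/2}h^{1/8}$. By the Gagliardo--Nirenberg inequality,
$$
\|\bar w\|_\infty+\|\nabla\bar w\|_\infty\leq C\|\bar w\|_2^{2/7}\leq CL^{-1/7}h^{1/28}.
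$$
For large $L$ this improves \eqref{wsmall} by a factor $2$. Hence $T=\infty$.

Now let $t_0\to0$. The solutions are bounded in every $H^k$, locally uniformly in $t>0$. A subsequence converges to a classical solution $u$ on $(0,\infty)$ which satisfies \eqref{wsmall} and \eqref{wl2}. In particular $u(t)\to u_0$ in $L^2$ as $t\to0$, so the energy equality holds from time $0$.

It remains to see that $u$ is a Leray solution. Put $u_n=u(\cdot+1/n)$, and let $u_n^\varrho$ solve the system regularized by a mollifier $\varrho$, with datum $u(1/n)$. The energy estimate for the difference reads
$$
\frac d{dt}\|u_n^\varrho-u_n\|_2\leq\|\nabla u_n\|_\infty\big(\|u_n^\varrho-u_n\|_2+\|\varrho*u_n-u_n\|_2\big).
$$
So we can choose $\varrho=\varrho_n$ with $\|u_n^{\varrho_n}-u_n\|_2\leq1/n$ on $[0,n]$. Then $u_n^{\varrho_n}\to u$ in $L^2$, locally uniformly on $[0,\infty)$.
\end{proof}

\begin{remark}\label{verif}
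For every $x^0=(0,0,z_0)\in\Sigma$, the drift $u(t,x^0+\cdot)$ satisfies Hypothesis~\ref{hyp} with $\delta=1/30$. Condition (i) is clear. For (ii), note that $|\chi_{s,t}(z)-1|\leq Cs^{-1/8}(|z-z_0|+\sqrt t)$, and compare $U$ with the integral in \eqref{oseen}. For small $t$ and $|x-x^0|\leq\sqrt t\,\log(1/t)$ we find
$$
\sqrt t\,|U-V|+t\,|\nabla(U-V)|\leq Ct^{3/8}\log^2(1/t),
$$
and \eqref{wsmall} gives (ii). From \eqref{om1}, \eqref{om2} and \eqref{wsmall} we also have, after enlarging $M$,
\begin{equation}\label{offaxis}
|\nabla u|\leq M\big(r^{-2}+t^{\delta-1}\big),\qquad |\partial_zu|\leq Mt^{\delta-1}\qquad\text{on }(0,1]\times\R^3 .
\end{equation}
\end{remark}

\subsection{Leray solutions near the initial time}

Let now $u$ be any Leray solution. For $x\in\R^3$, let $B_\rho$ be the ball of centre $x$ and radius $\rho$, and $Q_\rho=(0,\rho^2)\times B_\rho$. We set
$$
\Theta(\rho)=\frac1\rho\int_{B_\rho}|u_0|^2+\frac1\rho\int_{Q_\rho}|\nabla u|^2,\qquad H(\rho)=\frac1{\rho^3}\int_{Q_\rho}|u|^2 .
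$$
Both quantities are at most $C/\rho$, by the energy inequality. Let $S$ be the set of points $x$ such that $\Theta(\rho)$ does not tend to $0$ with $\rho$. We have $\Theta(\rho)\leq\rho^{-1}\int_{B_\rho}G$, where $G=|u_0|^2+\int_0^\infty|\nabla u|^2dt$ belongs to $L^1(\R^3)$. For any integrable $G$ this quotient tends to zero at $\m H^1$-almost every point \cite[Section 2.4.3]{EG}. Hence $\m H^1(S)=0$.

\begin{proposition}\label{speed}
Let $x\notin S$. Then, as $\rho\to0$,
$$
{\bf(a)}\quad H(\rho)\to0;\qquad\qquad{\bf(b)}\quad\frac1\rho\int_0^{\rho^2}\|u(t)\|_{L^\infty(B_\rho)}\,dt\to0 .
$$
\end{proposition}

\begin{proof}
We take $x=0$. Observe that $\Theta$ is bounded on $(0,\infty)$.

\textbf{(a)} Let $\phi\in C_c^\infty(B_1)$ have integral one. Put $\phi_\rho=\rho^{-3}\phi(\cdot/\rho)$ and $\bar u(t)=\int\phi_\rho\,u(t)$. By Poincar\'e's inequality,
$$
H(\rho)\leq C\Theta(\rho)+C\rho^2\sup\nolimits_{t\leq\rho^2}|\bar u(t)|^2 .
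$$
We test \eqref{ns} with $\Pi(\phi_\rho\mathbf e_i)$, which is bounded by $C(\rho+|y|)^{-3}$. For $t\leq\rho^2$ this gives
$$
|\bar u(t)|\leq\frac C{\rho^3}\int_{B_\rho}|u_0|+\frac C{\rho^4}\int_{Q_\rho}|\nabla u|+\sum_{j\geq0}\frac C{(2^j\rho)^3}\int_{Q_{2^j\rho}}|u|\,|\nabla u| .
$$
With $h=H^{1/2}$, the Cauchy--Schwarz inequality yields
$$
h(\rho)\leq C\Theta(\rho)^{1/2}+C\sum_{j\geq0}2^{-j}\Theta(2^j\rho)^{1/2}h(2^j\rho)\leq\ep(\rho)\big(1+h^*(\rho)\big).
$$
Here $h^*(\rho)=\sup_{\rho'\geq\rho}h(\rho')$ is finite, and $\ep(\rho)=C\sum_j2^{-j}\Theta(2^j\rho)^{1/2}$ tends to $0$. If $\ep\leq1/2$ on $(0,\rho_0]$, it follows that $h^*(\rho)\leq\max(1,h^*(\rho_0))$ for all $\rho$. So $H$ is bounded, and $h(\rho)\leq C\ep(\rho)\to0$.

\textbf{(b)} For $v\in H^1$, let $\m Fv$ be its Fourier transform in all variables and $v^\sharp=\m F^{-1}|\m Fv|$. By Parseval's identity and Hardy's inequality,
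\begin{equation}\label{hardy}
\int_0^\infty\|e^{t\Delta}\Pi\dv(v\otimes v)\|_\infty\,dt\leq C\int\frac{(|\m Fv|*|\m Fv|)(k)}{|k|}\,dk=C\int\frac{v^\sharp(y)^2}{|y|^2}\,dy\leq C\|\nabla v\|_2^2 .
\end{equation}
Let $\psi$ be a cutoff equal to $1$ on $B_{2\rho}$, supported in $B_{4\rho}$, with $|\nabla\psi|\leq C/\rho$. In \eqref{duhamel} we write
$$
u_0=\psi u_0+(1-\psi)u_0,\qquad u\otimes u=\psi u\otimes\psi u+(1-\psi^2)\,u\otimes u .
$$
We use $\|e^{t\Delta}\|_{L^2\to L^\infty}\leq Ct^{-3/4}$ for $\psi u_0$, and \eqref{hardy} for $\psi u\otimes\psi u$. These two terms contribute to $\int_0^{\rho^2}\|u\|_{L^\infty(B_\rho)}dt$ at most
$$
C\rho\,\big(\Theta^{1/2}+\Theta+H\big)(4\rho).
$$
For the two other terms we bound the kernels by $C|y|^{-3}$ and $C|y|^{-4}$. Their contribution to $|u|$ on $Q_\rho$ is at most
$$
\frac C\rho\sum_{j\geq1}2^{-j}\big(\Theta^{1/2}+H\big)(2^j\rho).
$$
The claim follows from (a) by dominated convergence.
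\end{proof}

\section{Application to Lagrangian trajectories}\label{sec-app}

\subsection{The exceptional set}

We can now prove the two main results.

\begin{theorem}\label{upper}
Let $u$ be a Leray solution. There is a set $S\subset\R^3$ with $\m H^1(S)=0$ such that, for every $x\notin S$ and every $\sigma>0$, equation \eqref{sde} has a strong solution and pathwise uniqueness holds.
\end{theorem}

\begin{proof}
We take the set $S$ of the previous subsection. Weak solutions exist, so by the Yamada--Watanabe theorem it suffices to prove pathwise uniqueness. Let $X,\bar X$ be two solutions from $x\notin S$ with the same noise.

\emph{(a) Density.} Let $t>0$. Choose $s\in(0,t/2)$ such that $u$ is classical near $s$ and $u(s+\cdot)$ is a Leray solution. The drift is bounded just before $s$, so $X_s$ has a density by Girsanov's theorem. By Proposition~\ref{galeati}, for a.e.\ $y$ the solution starting from $y$ at time $s$ is unique in law. By Lemma~\ref{compact}, it is the limit in law of the solutions with the divergence-free drifts $\varrho_n*u$, which satisfy \eqref{nash}. Conditioning on the past at time $s$, we conclude that $X_t$ has a density bounded by $Ct^{-3/2}$. The same is true of $\bar X_t$.

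\emph{(b) Confinement.} There is $t_1>0$ such that $\int_0^t\|u\|_{L^\infty(B_\rho)}ds\leq\rho/4$ whenever $t\leq t_1$ and $\rho\geq\sqrt t$. For small $\rho$ this is Proposition~\ref{speed}(b). For the other values it follows from the integrability of $\|u\|_\infty$. Put $R_t=\sqrt t+2\sigma\sup_{s\leq t}|W_s|$. For $s\leq t\leq t_1$ and up to the exit time from $B_{R_t}$, we have $|X_s-x|\leq3R_t/4$. Hence $X$ and $\bar X$ remain in $B_{R_t}$ on $[0,t]$.

\emph{(c) One-sided bound.} Let
$$
\mu_t=\frac{\<u(t,X_t)-u(t,\bar X_t),\,X_t-\bar X_t\>^+}{|X_t-\bar X_t|^2},
$$
with $\mu_t=0$ when $X_t=\bar X_t$. Denote by $\m M$ the Hardy--Littlewood maximal operator. For $v\in C^1$ and $y,y'\in B_\rho$ one has (see \cite[Appendix A]{CD})
$$
|v(y)-v(y')|\leq C|y-y'|\big(g(y)+g(y')\big),\qquad g=\m M\big(|\nabla v|\mathbf 1_{B_{5\rho}}\big).
$$
Taking $\rho=\infty$ and using (a) and the $L^2$ bound for $\m M$, we get $\E\mu_t\leq Ct^{-3/4}\|\nabla u(t)\|_2$ for a.e.\ $t$. So $\E\mu_t$ is locally integrable on $(0,\infty)$.

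For $t\leq t_1$ and $j\geq1$, let $\Omega_j=\{2^{j-1}\sqrt t\leq R_t<2^j\sqrt t\}$. Then $\P(\Omega_j)\leq C2^{-3j}$. Taking $\rho=2^j\sqrt t$ and using (b), we find in the same way
$$
\E\Big[\mathbf 1_{\Omega_j}\int_{t/2}^t\mu_s^2\,ds\Big]\leq Ct^{-3/2}\int_{Q_{5\rho}}|\nabla u|^2\leq Ct^{-1}2^j\,\Theta(5\cdot2^j\sqrt t).
$$
By the Cauchy--Schwarz inequality,
$$
\E\int_{t/2}^t\mu_s\,ds\leq C\sum_{j\geq1}2^{-j}\,\Theta(5\cdot2^j\sqrt t)^{1/2},
$$
which tends to $0$ with $t$. For fixed $T>0$ it follows that $\E\int_s^T\mu_t\,dt=o(\log(1/s))$ as $s\to0$. Thus $\exp(\int_s^T\mu_t\,dt)\leq s^{-1/4}$ with probability tending to one. By Gronwall's lemma and (b),
$$
|X_T-\bar X_T|\leq2R_s\exp\Big(\int_s^T\mu_t\,dt\Big).
$$
The law of $R_s/\sqrt s$ does not depend on $s$, so the right-hand side tends to $0$ in probability. Hence $X_T=\bar X_T$ almost surely.
\end{proof}

\begin{theorem}\label{lower}
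Let $\sigma>0$. There are a Leray solution $u$, which is smooth for $t>0$ and satisfies the energy equality, and a compact set $\Sigma\subset\R^3$ of Hausdorff dimension one, with the following property. For every $x\in\Sigma$, equation \eqref{sde} has a solution which is unique in law, pathwise uniqueness fails, and there is no strong solution.
\end{theorem}

\begin{proof}
Take $\Gamma\geq\Gamma_0(\sigma,1)$, the solution of Proposition~\ref{pinched}, and the set $\Sigma$ of \eqref{datum}. By Remark~\ref{verif}, Proposition~\ref{nostrong} applies at each point of $\Sigma$.
\end{proof}

\subsection{The Constantin--Iyer formula}

Let $u$ be the solution of Proposition~\ref{pinched}. By \eqref{offaxis}, near any point $a$ with $a_h\neq0$ the Lipschitz constant of $u(t,\cdot)$ is integrable in time. For positive times $u(t,\cdot)$ is globally Lipschitz. So, for every continuous path $W$, equation \eqref{sde} has exactly one solution $X_t(a)$ starting from such a point. On $\{a_h\neq0\}$, the map $a\mapsto X_t(a)$ is injective, of class $C^1$, and preserves volume. Let $O_t$ be its range and $A_t$ its inverse. We set
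$$
G_t(x)=\min\Big(|\nabla A_t(x)|,\ \big|\nabla A_t(x)^Tu_0(A_t(x))\big|\Big)\quad\text{for }x\in O_t,\qquad G_t(x)=0\quad\text{otherwise}.
$$

\begin{theorem}\label{divergence}
Let $\sigma>0$ and $\alpha>0$. If $\Gamma$ is large enough, then
$$
\E\big[G_t(x)^\alpha\big]=\infty\qquad\text{for every }t>0\text{ and every }x\in\R^3 .
$$
In particular, there is a Leray solution for which the expectation in \eqref{ci} converges absolutely at no point of $(0,\infty)\times\R^3$.
\end{theorem}

\begin{proof}
Fix $K\geq1$ with $(2K-1)\alpha>3$, and let $\Gamma\geq\Gamma_0(\sigma,K)$. We work near $0\in\Sigma$, with $\delta=1/30$. For small $\rho$ let $\m D_\rho=\{\rho\leq|a_h|\leq2\rho,\ |a_3|\leq\rho\}$. Keeping only $s\in[\rho^2,2\rho^2]$ in \eqref{datum}, we see that $|u_0|\geq c/\rho\geq1$ on $\m D_\rho$. For $a\in\m D_\rho$ put
$$
\ell_t=\big(\nabla X_t(a)^T\big)^{-1}\frac{u_0(a)}{|u_0(a)|}.
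$$
Then $G_t(X_t(a))\geq|\ell_t|$, $\ell_0$ is a horizontal unit vector, and $d\ell_t=-\nabla u(t,X_t(a))^T\ell_t\,dt$. Write $\ell^3$ for the vertical component of $\ell$, and $v=(\ell_h)^\perp$.

\emph{(a) Short times.} Let $t_0=c_0\rho^2$ and
$$
\Omega_0=\Big\{2M\sqrt{t_0}+\sigma\sup\nolimits_{t\leq t_0}|W_t|\leq\rho/2\Big\}.
$$
We fix $c_0$ so small that $\P(\Omega_0)\geq7/8$ and $4Mc_0\leq1/4$. On $\Omega_0$ the path stays at distance at least $\rho/2$ from the axis until $t_0$. By \eqref{offaxis}, $\int_0^{t_0}|\nabla u(t,X_t(a))|\,dt\leq1/2$ for small $\rho$. Hence $1/2\leq|\ell_t|\leq2$ on $[0,t_0]$. The second bound in \eqref{offaxis} then gives $|\ell^3_{t_0}|\leq Ct_0^\delta$, and so $|v_{t_0}|\geq1/4$.

\emph{(b) Growth.} Fix a small $t_*\leq t_{\delta/2}$, independent of $\rho$, and suppose that $t_0<t_*$. Let $\tau=t_0$ outside $\Omega_0$, and on $\Omega_0$ let
$$
\tau=t_*\wedge\tau_W\wedge\inf\{t\geq t_0:\ |\ell^3_t|=|v_t|\}.
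$$
On $[t_0,\tau)$ we have $|\ell_t|\leq2|v_t|$ and
$$
|X_t(a)|\leq\big(3c_0^{-1/2}+2M\big)\sqrt t+\sigma|W_t|\leq\sqrt t\,\log(1/t).
$$
Any traceless $2\times2$ matrix $B$ satisfies $(-B^Ty)^\perp=By^\perp$. By Hypothesis~\ref{hyp}(ii), the pair $(X(a)_h,v)$ therefore solves the equations of Proposition~\ref{growth}, with $\sqrt t\,|e_t|\leq t^\delta\leq\eta$ and $t|f_t|\leq2t^\delta|v_t|\leq\eta|v_t|$.

By \eqref{lil}, with probability at least $1/2$ the event $\Omega_0$ occurs, $\tau_W>t_*$, and \eqref{grow} holds with $\ep=\delta/2$ for all $t_0\leq s\leq t\leq\tau$. In this case $|v_s|\leq s^{-\delta/2}|v_\tau|$ on $[t_0,\tau]$, so that
$$
|\ell^3_\tau|\leq Ct_0^\delta|v_{t_0}|+2M\int_{t_0}^\tau s^{\delta-1}|v_s|\,ds\leq Ct_*^{\delta/2}|v_\tau|<|v_\tau| .
$$
Hence $\tau=t_*$, $|X_{t_*}(a)|\leq1$, and
$$
|\ell_{t_*}|\geq\tfrac14\,t_0^{\delta/2}(t_*/t_0)^K\geq c(t_*)\,\rho^{1-2K}.
$$
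Since the flow preserves volume,
$$
\int_{|y|\leq1}\E\big[G_{t_*}(y)^\alpha\big]\,dy\geq c(t_*)\,\rho^{3-(2K-1)\alpha}.
$$
Letting $\rho\to0$, we see that this integral is infinite for all small $t_*$.

\emph{(c) Conclusion.} Given $t>0$ and $x\in\R^3$, take such a $t_*<t$. Let $\Psi$ be the inverse of the flow from time $t_*$ to time $t$. It is a diffeomorphism of $\R^3$, independent of $G_{t_*}$. Since $\nabla u$ is bounded on $[t_*,t]$, the matrix $(\nabla\Psi)^{-1}$ is bounded by a deterministic constant. From $A_t=A_{t_*}\circ\Psi$ we get $G_t(x)\geq c\,G_{t_*}(\Psi(x))$. Finally, $\Psi(x)$ is obtained by solving an equation with bounded drift driven by the time-reversed Brownian motion. By \eqref{aronson}, its density is bounded below on the unit ball. Therefore
$$
\E\big[G_t(x)^\alpha\big]\geq c\int_{|y|\leq1}\E\big[G_{t_*}(y)^\alpha\big]\,dy=\infty .\qedhere
$$
\end{proof}

\begin{remark}\label{last}
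For the same $u$, the flow $(t,a)\mapsto X_t(a)$ has no version which is continuous on $[0,\infty)\times\R^3$. Otherwise, letting $a$ tend to a point of $\Sigma$ would produce a strong solution from that point, against Theorem~\ref{lower}.

Theorem~\ref{divergence} concerns \eqref{ci} as it is written. It does not exclude a renormalized formula in which a limit is taken after the expectation. Also, in our example the only singular time is $t=0$, so it says nothing about \eqref{ci} for Leray solutions with smooth data.
\end{remark}

\end{document}
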